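# Instance optimality of adaptive finite element methods with Dörfler and separate marking

Claude

*Autonomous unpublished manuscript*

**Abstract.** Carstensen and Rabus proved that the adaptive algorithm SAFEM attains optimal algebraic rates if its bulk parameter $\theta$ and its separation parameter $\kappa$ are small. We add an axiom on the finest common coarsening of two meshes and prove that the unchanged algorithm, run with near-best data approximation, is instance optimal in any dimension. With localized discrete reliability, the same axiom gives optimal rates for all $\theta\in(0,1)$ and $\kappa>0$. For the mixed and least-squares methods of Carstensen and Rabus, and for the standard conforming method with Dörfler marking, we prove instance optimality for all parameters.

## 1. Known and new results

Let $\sigma(T)$ be the error estimator on a mesh $T$, and let $\#T=|T|-|T_0|$ be the number of elements added to the initial mesh. Set
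$$E(n)=\min\{\sigma(S):\#S\le n\}.$$
An algorithm with output $(T_\ell)$ is *rate optimal* if $E(n)=O(n^{-s})$ implies $\sigma(T_\ell)=O((\#T_\ell)^{-s})$. It is *instance optimal* if there is a constant $C$ such that
$$\sigma(T_\ell)\le C\,E\big(\lfloor \#T_\ell/C\rfloor\big)\qquad\text{for all }\ell. \tag{1}$$
Instance optimality is the stronger property. It compares each computed mesh with every mesh of proportionally smaller size, and it involves no approximation class.

**Known results on rates.** Rate optimality of Dörfler marking for small $\theta$ is due to Stevenson [S1] and Cascón, Kreuzer, Nochetto and Siebert [CKNS]. It was axiomatized in [CFPP]. Carstensen and Rabus [CR, Theorem 2.1] extended it to separate marking, for small $\theta$ and $\kappa$. Feischl [F] weakened the quasi-orthogonality axiom.

Diening and Kreuzer [DK] showed that the usual axioms cannot give all $\theta<1$. Diening and Storn [DS] recently obtained all $\theta<1$ from an additional axiom, estimator concentration, which they verified for conforming elements for the Poisson problem. Recent rate results for other algorithms concern maximum marking [L] and least-squares methods under a data-visibility condition [D].

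**Known results on instance optimality.** It is known for algorithms with a coarsening step [BDD, FGN], and for a modified maximum marking strategy in two dimensions [DKS, KS, IP]. To my knowledge it has not been proved for Dörfler marking without coarsening, for any $\theta$, even for the Poisson problem.

**New results.** Let $T\wedge S$ be the finest common coarsening of two meshes. The new axiom is
$$\sigma(T\wedge S)\le\Lambda_M\big(\sigma(T)+\sigma(S)\big)\qquad\text{for all meshes }T,S. \tag{M}$$
It is a weak relative of the lower diamond estimate of [DKS]. It holds whenever $\sigma^2$ is equivalent to a sum of elementwise best-approximation errors.

- Theorem 1 upgrades the conclusion of [CR] from rate optimality to instance optimality.
- Theorem 2 derives optimal rates for all $\theta$ and $\kappa$ from (M), without assuming estimator concentration. It also covers nonlinear problems.
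- Theorem 3 proves instance optimality for all parameters for both examples of [CR] and for the method studied in [DS].

## 2. Setting and statements

### 2.1 Meshes

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain. Let $T_0$ be a conforming simplicial mesh satisfying the matching condition of [S2]. Let $\mathbb T$ be the set of its conforming refinements by newest vertex bisection; "mesh" means a member of $\mathbb T$.

Let $\operatorname{bis}(T)$ be the set of simplices bisected in passing from $T_0$ to $T$. Then $\#T=|\operatorname{bis}(T)|$. The mesh $\hat T$ refines $T$, written $T\le\hat T$, exactly when $\operatorname{bis}(T)\subseteq\operatorname{bis}(\hat T)$. In that case $|T\setminus\hat T|\le\#\hat T-\#T$.

We write $\operatorname{gen}K$ for the generation of $K$ and put $h_K=|K|^{1/d}\approx\operatorname{diam}K\approx2^{-\operatorname{gen}K/d}$. For $U\le T$, an element $K\in T$ lies *$k$ generations below $U$* if its generation exceeds that of the element of $U$ containing it by $k$.

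For $\mathcal A\subseteq T$, let $\mathcal N_T(\mathcal A)$ be the set of elements of $T$ that intersect an element of $\mathcal A$, and let $\mathcal N_T^r$ be the $r$-th iterate. The mesh $\operatorname{Refine}(T,\mathcal M)$ is the coarsest refinement of $T$ in which all elements of $\mathcal M$ are bisected.

We use four published facts.

- **(F1)** The overlay $T\vee S$, defined by $\operatorname{bis}(T\vee S)=\operatorname{bis}(T)\cup\operatorname{bis}(S)$, is a mesh. So is the set $Q_n$ of all simplices of generation $n$ [CKNS, S2].
- **(F2)** If $V_0=T_0$ and $V_{i+1}=\operatorname{Refine}(V_i,\mathcal M_i)$, then $\#V_n\lesssim\sum_{i<n}|\mathcal M_i|$ [BDD; S2, Theorem 6.1].
- **(F3)** Every $K'\in\operatorname{Refine}(T,\{K\})\setminus T$ satisfies $\operatorname{gen}K'\le\operatorname{gen}K+1$ and $\operatorname{dist}(K',K)\lesssim h_{K'}$ [S2, Theorems 5.1 and 5.2].
- **(F4)** There is an integer $g_*\ge1$ such that intersecting elements of a mesh differ by at most $g_*$ generations, and every element of $\operatorname{Refine}(T,\mathcal M)$ lies at most $g_*$ generations below $T$ [GSS].

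### 2.2 Algorithm and axioms

As in [CR], we are given nonnegative indicators $\eta(T,K)$ and $\mu(K)$, and distances $\delta(T,\hat T)\ge0$ for $T\le\hat T$. Set
$$\eta^2(T,\mathcal A)=\sum_{K\in\mathcal A}\eta^2(T,K),\qquad \mu^2(\mathcal A)=\sum_{K\in\mathcal A}\mu^2(K).$$
Put $\eta(T)=\eta(T,T)$ and $\sigma^2(T)=\eta^2(T)+\mu^2(T)$. A subscript $\ell$ refers to $T_\ell$. For $t>0$, a data approximation routine returns a mesh $D(t)$ with $\mu^2(D(t))\le t$.

**SAFEM.** For $\ell=0,1,\dots$:

- *Case A: $\mu_\ell^2\le\kappa\eta_\ell^2$.* Choose $\mathcal M_\ell\subseteq T_\ell$ with $\eta^2(T_\ell,\mathcal M_\ell)\ge\theta\eta_\ell^2$, of minimal cardinality up to a fixed factor. Set $T_{\ell+1}=\operatorname{Refine}(T_\ell,\mathcal M_\ell)$.
- *Case B: otherwise.* Set $D_\ell=D(\rho_B\mu_\ell^2)$ and $T_{\ell+1}=T_\ell\vee D_\ell$.

For $\mu=0$ this is the standard adaptive loop with Dörfler marking.

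The following are our **standing axioms**. They hold for all $T\le\hat T$, with $\rho_2<1$ and $\Lambda_6,\Lambda_7\ge1$.

- **(A1)** $|\eta(\hat T,T\cap\hat T)-\eta(T,T\cap\hat T)|\le\Lambda_1\delta(T,\hat T)$.
- **(A2)** $\eta(\hat T,\hat T\setminus T)\le\rho_2\,\eta(T,T\setminus\hat T)+\Lambda_2\delta(T,\hat T)$.
- **(A4)** The output satisfies $\sum_{j=\ell}^{\ell+n-1}\delta^2(T_j,T_{j+1})\le\Lambda_4(n)\sigma^2(T_\ell)$ for all $\ell,n$, where $\Lambda_4(n)/n\to0$.
- **(B2)** $\mu(\hat T)\le\Lambda_6\mu(T)$.
- **(QM)** $\sigma(\hat T)\le\Lambda_7\sigma(T)$.

These are axioms of [CR], except that (A4) is relaxed as in [F]. Throughout, $0<\rho_B<\Lambda_6^{-2}$. A restriction of this kind also appears in [CR, Theorem 4.1]; without it, Case B need not refine at all. In all examples $\Lambda_6=1$.

The other two axioms of [CR] are as follows.

- **(A3)** For $T\le\hat T$ there is a set $\mathcal R$ with $T\setminus\hat T\subseteq\mathcal R\subseteq T$, $|\mathcal R|\le\Lambda_{\rm ref}|T\setminus\hat T|$, and
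$$\delta^2(T,\hat T)\le\Lambda_3\big(\eta^2(T,\mathcal R)+\mu^2(T)\big)+\hat\Lambda_3\eta^2(\hat T).$$
- **(B1)** $\#D(t)\le\Lambda_5t^{-1/(2s)}$ for all $t>0$.

Axiom (B1) only concerns a rate. For instance optimality we use its near-best form.

- **(B1\*)** $D(t)\le D(t')$ for $t'\le t$, and $\#D(t)\le\Lambda_B\#S$ whenever $\mu^2(S)\le t/\Lambda_B$.

The routine APPROX proposed in [CR] satisfies (B1\*) if bisecting an element never increases the sum of $\mu^2$. Indeed, the Binev–DeVore algorithm runs through a fixed increasing sequence of partitions and stops at the first $P$ with $\mu^2(P)\le t$. By [BD, Section 5], there are $c,C>0$ with $\#P\le C\#P'$ for every partition $P'$ satisfying $\mu^2(P')\le ct$. Conforming completion preserves nestedness and, by (F2), increases $\#P$ by at most a constant factor.

Finally, we adapt the estimator concentration axiom of [DS] to separate marking.

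- **(C)** For each $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $T\le\hat T$, some $\mathcal R\subseteq T$ satisfies
$$|\mathcal R|\le C_\varepsilon(\#\hat T-\#T),\qquad \eta(T,T\setminus\mathcal R)\le\varepsilon\sigma(T)+C_\varepsilon\sigma(\hat T).$$

Hidden constants depend only on $T_0$, the parameters of the algorithm and the constants in the axioms. In Theorem 2 they depend on $s$ but not on $\Lambda_5$.

### 2.3 Abstract results

**Theorem 1 (instance optimality).** *Assume the standing axioms, (M) and (B1\*). Assume also one of the following:*

*(a) Axiom (A3) holds and $\Lambda_1^2\Lambda_3(\theta+\kappa)<1-\theta$.*

*(b) Axiom (C) holds, and $\theta\in(0,1)$ and $\kappa>0$ are arbitrary.*

*Then SAFEM satisfies (1).*

The inequality in (a) is exactly the condition $\theta<\theta_0$ of [CR, Theorem 2.1]. Their further condition $\kappa<\kappa_0$ is not needed.

Put $A_s=\sup_{n\ge0}(1+n)^sE(n)$. With an integer $C$, estimate (1) gives $\sup_\ell(1+\#T_\ell)^s\sigma_\ell\le C^{1+s}A_s$ for all $s>0$. It also transfers non-algebraic decay of $E$, such as $n^{-s}(\log n)^t$ or $\exp(-cn^\alpha)$ (with a smaller $c$).

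**Theorem 2 (optimal rates for all parameters).** *Assume the standing axioms, (M) and (B1). Suppose that (A4) holds for every increasing sequence of meshes. Suppose also that, for some $r\ge0$ and all $T\le\hat T$,*
$$\delta^2(T,\hat T)\le\Lambda_3\big(\eta^2(T,\mathcal P)+\mu^2(\mathcal P)\big),\qquad\mathcal P=\mathcal N_T^r(T\setminus\hat T). \tag{A3loc}$$
*Then, for every $\theta\in(0,1)$ and every $\kappa>0$,*
$$\Lambda_5^s+\sup_\ell\,(1+\#T_\ell)^s\sigma_\ell\approx\Lambda_5^s+A_s .$$

The one-dimensional counterexample of [DK] satisfies every axiom of Theorem 2 except (M), with $\mu=0$ and $r=0$.

### 2.4 Results for concrete methods

Let $f\in L^2(\Omega)$, let $u\in H_0^1(\Omega)$ solve $-\Delta u=f$, and let $p=\nabla u$. We write $\mathcal S^m(T)$ for the Lagrange space of degree $m$, and $\mathcal S^m_0(T)$ for its subspace with zero boundary values. The mean of $v$ on $K$ is $\bar v_K$. Brackets denote jumps, or traces on $\partial\Omega$, and $\nu,\tau$ are unit normals and tangents.

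**(I) Conforming FEM.** Here $d\ge2$ and $m\ge1$ are arbitrary, $u_T\in\mathcal S_0^m(T)$ is the Galerkin solution, $\mu=0$, and
$$\eta^2(T,K)=h_K^2\|f+\Delta u_T\|_K^2+h_K\|[\nabla u_T]\cdot\nu\|^2_{\partial K\setminus\partial\Omega}.$$

The next two methods are those of [CR, Sections 5 and 6]. For them, $\Omega\subset\mathbb R^2$ is simply connected, $\mu(K)=\|f-\bar f_K\|_K$, and $D$ is APPROX.

**(II) Mixed FEM.** The pair $(p_T,u_T)\in RT_0(T)\times P_0(T)$ satisfies $\operatorname{div}p_T|_K=-\bar f_K$ and $(p_T,q)+(u_T,\operatorname{div}q)=0$ for all $q\in RT_0(T)$. The indicator is
$$\eta^2(T,K)=h_K^2\|p_T\|_K^2+h_K\|[p_T]\cdot\tau\|^2_{\partial K}.$$

**(III) Least-squares FEM.** The pair $(p_T,u_T)$ minimizes $\|f+\operatorname{div}q\|^2+\|q-\nabla v\|^2$ over $RT_0(T)\times\mathcal S^1_0(T)$. The indicator is
$$\eta^2(T,K)=\|p_T-\overline{(p_T)}_K\|_K^2+h_K\|[p_T]\cdot\tau\|^2_{\partial K}+h_K\|[\nabla u_T]\cdot\nu\|^2_{\partial K\setminus\partial\Omega}.$$

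**Theorem 3.** *For (I), (II) and (III), SAFEM satisfies (1) for every $\theta\in(0,1)$, $\kappa>0$ and $\rho_B\in(0,1)$. The constant does not depend on $f$.*

By (9) below, $\sigma$ may be replaced in (1) by the error in the natural norm for (II) and (III), and by the energy error plus oscillation for (I).

## 3. Preliminaries

**Lemma 4.** *The partition $T\wedge S$ defined by $\operatorname{bis}(T\wedge S)=\operatorname{bis}(T)\cap\operatorname{bis}(S)$ is a mesh. Each of its elements belongs to $T$ or to $S$, and*
$$\#(T\vee S)-\#T=\#S-\#(T\wedge S). \tag{2}$$

This lattice structure is known (see [DKS] for $d=2$). We include the proof.

*Proof.* An element $K$ of $T\wedge S$ has all its proper ancestors in both $\operatorname{bis}(T)$ and $\operatorname{bis}(S)$, and is itself missing from one of them. So $K\in T$ or $K\in S$.

Let $K,K'\in T\wedge S$ intersect, and say $K\in T$. Since $K'$ is a union of elements of $T$, the set $K\cap K'$ is a union of faces of $K$. It is convex, so it is a single face of $K$. By the same argument it is a face of $K'$. This proves conformity. Identity (2) is inclusion–exclusion. ∎

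**Lemma 5.** *Let $U\le T$, and define $V_0=U$ and $V_{i+1}=\operatorname{Refine}(V_i,V_i\setminus T)$. Then:*

1. *$V_i\le T$ for all $i$, $V_i=T$ for large $i$, and $\sum_i|V_i\setminus T|\le\#T-\#U$.*
2. *Every element of $V_i$ lies at most $ig_*$ generations below $U$. In particular $|V_i|\le2^{ig_*}|U|$.*
3. *Every element of $V_{i+k}\setminus T$ lies at least $k$ generations below $V_i$.*

*Proof.* Minimality of Refine gives $V_i\le T$ by induction. The marked sets $V_i\setminus T$ are disjoint subsets of $\operatorname{bis}(T)\setminus\operatorname{bis}(U)$, and they are nonempty until $V_i=T$. This proves part 1. Part 2 follows from (F4).

An element of $V_{i+k}\setminus T$ belongs to $\operatorname{bis}(T)$. So do the elements of $V_i,\dots,V_{i+k-1}$ that contain it. Hence each of these was marked, which proves part 3. ∎

By part 1, a step in Case B is a sequence of calls of Refine with at most $\#T_{j+1}-\#T_j$ marked elements in total. Thus (F2) gives, in every dimension,
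$$\#T_\ell\lesssim\sum_{j<\ell,\ \text{Case A}}|\mathcal M_j|+\sum_{j<\ell,\ \text{Case B}}|\operatorname{bis}(D_j)\setminus\operatorname{bis}(T_j)|. \tag{3}$$

**Lemma 6.** *Assume the standing axioms. For all $\theta\in(0,1)$ and $\kappa>0$ there is $\gamma_0\in(0,1)$ with $\sigma_{\ell+n}\lesssim\gamma_0^n\sigma_\ell$ for all $\ell,n\ge0$.*

*Proof.* Let $j$ be in Case A. Axioms (A1) and (A2) and Young's inequality give
$$\eta_{j+1}^2\le(1+\lambda)\big(1-(1-\rho_2^2)\theta\big)\eta_j^2+(1+\lambda^{-1})(\Lambda_1^2+\Lambda_2^2)\,\delta^2(T_j,T_{j+1}).$$
Fix $\lambda>0$ so small that the coefficient of $\eta_j^2$ is less than one.

Let $j$ be in Case B. Then $\sigma_{j+1}^2\lesssim\sigma_j^2\le(1+\kappa^{-1})\mu_j^2$. Every later mesh refines $D_j$, so $\mu_i^2\le\Lambda_6^2\rho_B\mu_j^2$ for all $i>j$. Since $\Lambda_6^2\rho_B<1$, the sum of $\mu_j^2$ over all $j\ge\ell$ in Case B is $\lesssim\mu_\ell^2$.

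Sum the bounds for $\eta_{j+1}^2$ over $\ell\le j<\ell+n$, absorb the terms $\eta_j^2$, and use (A4). Since $\mu_j^2\le\kappa\eta_j^2$ in Case A, we obtain the second inequality in
$$(n+1)\sigma_{\ell+n}^2\le\Lambda_7^2\sum_{j=\ell}^{\ell+n}\sigma_j^2\lesssim(1+\Lambda_4(n))\,\sigma_\ell^2 .$$
The first inequality is (QM). Hence $\sigma_{\ell+n_0}\le\sigma_\ell/2$ for some fixed $n_0$ and all $\ell$. Iterating and using (QM) proves the claim. ∎

## 4. Proof of Theorem 1

Fix $\ell$. We may assume $\#T_\ell>0$ and $\sigma_\ell>0$. By (QM), $\sigma_j\ge\sigma_\ell/\Lambda_7$ for $j\le\ell$. For $t>0$ define
$$N(t)=\min\{\#S:\sigma(S)\le t\}=\big|\{n\ge0:E(n)>t\}\big| .$$
This number is finite by Lemma 6.

**Step 1: comparison.** This step follows [S1, CR, DS]. We claim that there is $\xi\in(0,1)$ such that, for every $j$ in Case A,
$$\hat T\ge T_j\ \text{ and }\ \sigma(\hat T)\le\xi\sigma_j\quad\Longrightarrow\quad|\mathcal M_j|\lesssim\#\hat T-\#T_j. \tag{4}$$

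By the almost minimal cardinality of $\mathcal M_j$, it suffices to show that the set $\mathcal R$ from (A3) or (C) satisfies $\eta^2(T_j,\mathcal R)\ge\theta\eta_j^2$. Suppose it does not. Then $\eta(T_j,T_j\setminus\mathcal R)>\sqrt{1-\theta}\,\eta_j$. Recall that $\sigma_j\le\sqrt{1+\kappa}\,\eta_j$.

Under (a), we have $T_j\setminus\mathcal R\subseteq T_j\cap\hat T$. So (A1) and (A3) give
$$\eta(T_j,T_j\setminus\mathcal R)\le\Big((1+\Lambda_1\hat\Lambda_3^{1/2})\,\xi\sqrt{1+\kappa}+\Lambda_1\sqrt{\Lambda_3(\theta+\kappa)}\Big)\eta_j .$$
This is a contradiction for small $\xi$.

Under (b), we have $\eta(T_j,T_j\setminus\mathcal R)\le(\varepsilon+C_\varepsilon\xi)\sqrt{1+\kappa}\,\eta_j$. This is a contradiction if first $\varepsilon$ and then $\xi$ is chosen small.

**Step 2: the marked set is bounded by an increment of $N$.** Put $a=\xi/\Lambda_7<1$ and $b=\max\{1,2\Lambda_M\}$. For $j<\ell$ in Case A, choose $S$ with $\sigma(S)\le a\sigma_j$ and $\#S=N(a\sigma_j)$.

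By (QM), implication (4) applies to $\hat T=T_j\vee S$. By (M), we have $\sigma(T_j\wedge S)\le b\sigma_j$, and therefore $\#(T_j\wedge S)\ge N(b\sigma_j)$. Identity (2) now gives
$$|\mathcal M_j|\lesssim\#S-\#(T_j\wedge S)\le N(a\sigma_j)-N(b\sigma_j)=\big|\{n:a\sigma_j<E(n)\le b\sigma_j\}\big|. \tag{5}$$
The usual proof of rate optimality discards the term $\#(T_j\wedge S)$. Keeping it lets us sum (5) without any assumption on the growth of $N$.

**Step 3: summation in Case A.** Suppose an integer $n$ is counted in (5) at two levels $j<j'$. Then
$$a\sigma_j<b\sigma_{j'}\lesssim\gamma_0^{j'-j}\sigma_j,$$
so $j'-j\lesssim1$. Each $n$ is therefore counted a bounded number of times. Moreover, every counted $n$ satisfies $E(n)>a\sigma_\ell/\Lambda_7$. Hence
$$\sum_{j<\ell,\ \text{Case A}}|\mathcal M_j|\lesssim N(a\sigma_\ell/\Lambda_7).$$

**Step 4: summation in Case B.** Suppose Case B occurs before level $\ell$. Let $i<\ell$ be the level in Case B with the smallest tolerance. The sets
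$$\operatorname{bis}(D_j)\setminus\operatorname{bis}(T_j)=\operatorname{bis}(T_{j+1})\setminus\operatorname{bis}(T_j)$$
in (3) are pairwise disjoint. By the nestedness in (B1\*), they all lie in $\operatorname{bis}(D_i)$. So the second sum in (3) is at most $\#D_i$.

The tolerance satisfies $\rho_B\mu_i^2\ge\rho_B\frac{\kappa}{1+\kappa}\sigma_i^2\gtrsim\sigma_\ell^2$. Since $\mu\le\sigma$, axiom (B1\*) gives $\#D_i\le\Lambda_BN(c'\sigma_\ell)$ for a constant $c'>0$.

**Step 5: conclusion.** By (3) and Steps 3 and 4, there are constants $C_1,c>0$ with
$$\#T_\ell\le C_1N(c\sigma_\ell).$$
Take an integer $C>\max\{1,C_1,1/c\}$. Then $n=\lfloor\#T_\ell/C\rfloor<N(c\sigma_\ell)$, which means $E(n)>c\sigma_\ell$. This proves (1). ∎

## 5. Proof of Theorem 2

The idea is to rebuild $T$ from $T\wedge S$ by Lemma 5. After boundedly many steps, the elements of $T$ already reached carry almost all of $\eta(T)$.

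**Lemma 7.** *Under the assumptions of Theorem 2, for each $\varepsilon>0$ there is $C_\varepsilon$ with the following property. For all meshes $T,S$, some $\mathcal R\subseteq T$ satisfies*
$$|\mathcal R|\le C_\varepsilon|S|,\qquad\eta(T,T\setminus\mathcal R)\le\varepsilon\,\sigma(T\wedge S)+\Lambda_2\Lambda_3^{1/2}\Lambda_6\,\mu(S).$$

*Proof.* Apply Lemma 5 with $U=T\wedge S$. Put $i_0=2rg_*+1$ and
$$U_k=V_{ki_0},\qquad\mathcal P_k=\mathcal N^r_{U_k}(U_k\setminus T),\qquad b_k=\eta(U_k,\mathcal P_k).$$

Elements of $U_{k+1}\setminus T$ lie at least $i_0$ generations below $U_k$. If two elements of $U_{k+1}$ intersect, so do the elements of $U_k$ containing them. By (F4), their numbers of generations below $U_k$ then differ by at most $2g_*$. Since $i_0>2rg_*$, it follows that
$$\mathcal P_{k+1}\subseteq U_{k+1}\setminus U_k. \tag{6}$$

We also have $U_k\setminus U_{k+1}\subseteq U_k\setminus T\subseteq\mathcal P_k$. So (A2) gives
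$$b_{k+1}\le\rho_2b_k+\Lambda_2\delta(U_k,U_{k+1}).$$
The triangle inequality in $\ell^2$ and (A4) yield
$$\sum_{k=0}^nb_k^2\le\frac{1+\Lambda_2^2\Lambda_4(n)}{(1-\rho_2)^2}\,\sigma^2(U_0).$$
Since $\Lambda_4(n)/n\to0$, there are $n$, depending only on $\varepsilon$ and the constants in the axioms, and $k\in\{1,\dots,n\}$ such that
$$(\rho_2+\Lambda_2\Lambda_3^{1/2})\,b_k\le\varepsilon\sigma(U_0).$$

Set $\mathcal R=T\cap U_k$. By Lemma 5, $|\mathcal R|\le2^{ni_0g_*}|U_0|\le2^{ni_0g_*}|S|$. Axioms (A2) and (A3loc) for the pair $U_k\le T$ give
$$\eta(T,T\setminus\mathcal R)\le\rho_2b_k+\Lambda_2\Lambda_3^{1/2}\big(b_k+\mu(\mathcal P_k)\big).$$

It remains to bound $\mu(\mathcal P_k)$. By (6), each $K\in\mathcal P_k$ is properly contained in some $K_0\in U_0$. Since $U_k\le T$, we have $K_0\notin T$, so $K_0\in S$ by Lemma 4. Thus $K\notin\operatorname{bis}(S)$, and so $K\in U_k\vee S$. By (B2), $\mu(\mathcal P_k)\le\mu(U_k\vee S)\le\Lambda_6\mu(S)$. ∎

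*Proof of Theorem 2.* For the upper bound, assume $A_s<\infty$ and fix $\ell$ with $\sigma_\ell>0$. The function $N$ of Section 4 satisfies $N(t)\le(A_s/t)^{1/s}$. Also $\sigma_j\le\Lambda_7\sigma_0\le\Lambda_7A_s$ for all $j$.

Let $j<\ell$ be in Case A, and let $a\in(0,1)$. Choose $S$ with $\sigma(S)\le a\sigma_j$ and $\#S=N(a\sigma_j)$. Lemma 7 and (M) give a set $\mathcal R$ with
$$\eta(T_j,T_j\setminus\mathcal R)\le\big(2\Lambda_M\varepsilon+\Lambda_2\Lambda_3^{1/2}\Lambda_6a\big)\sqrt{1+\kappa}\;\eta_j .$$
Fix $\varepsilon$ and $a$ so that the coefficient of $\eta_j$ is at most $\sqrt{1-\theta}$. Then $\mathcal R$ satisfies the marking criterion, so
$$|\mathcal M_j|\lesssim|T_0|+N(a\sigma_j)\lesssim(A_s/\sigma_j)^{1/s}.$$

In Case B, (B1) gives $\#D_j\lesssim\Lambda_5\sigma_j^{-1/s}$. By (3) and Lemma 6,
$$1+\#T_\ell\lesssim(A_s^{1/s}+\Lambda_5)\sum_{j\le\ell}\sigma_j^{-1/s}\lesssim(A_s^{1/s}+\Lambda_5)\,\sigma_\ell^{-1/s}.$$
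This is the upper bound.

The lower bound is proved as in [CR]. Suppose $\#T_\ell\le n<\#T_{\ell+1}$. Then $\sigma_\ell>0$ and $(1+n)^sE(n)\le(\#T_{\ell+1})^s\sigma_\ell$. By (F4) and (B1), $\#T_{\ell+1}\lesssim1+\#T_\ell+\Lambda_5\sigma_\ell^{-1/s}$, which gives the required bound. If no such $\ell$ exists, the meshes are eventually constant, and $E(n)=0$ by Lemma 6. ∎

## 6. Locality of Galerkin projections

This section provides the tool for verifying (C). For method (I), axiom (C) was proved in [DS] through fractional Sobolev stability of the Ritz projection. We use a different argument, based on Lemma 5 and symmetry, which also covers (II) and (III).

Fix $m\ge1$; constants may now depend on $m$. Let $X_T$ be the space of vector fields that are piecewise polynomial of degree at most $m$ on $T$. We treat two settings at once:

- **(G)** $W_T=\nabla\mathcal S_0^m(T)$ and $|g|_K^2=h_K^2\|\operatorname{div}g\|_K^2+h_K\|[g]\cdot\nu\|_{\partial K\setminus\partial\Omega}^2$.
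- **(R)** $d=2$, $W_T=\operatorname{Curl}\mathcal S^m(T)$ and $|g|_K^2=h_K^2\|\operatorname{rot}g\|_K^2+h_K\|[g]\cdot\tau\|_{\partial K}^2$.

Put $|g|_{\mathcal B}^2=\sum_{K\in\mathcal B}|g|_K^2$. Let $P_T$ and $\Pi_T$ be the $L^2$-orthogonal projections onto $W_T$ and $X_T$. With $\rho=2^{-1/(2d)}$, the following standard properties hold for $U\le T$.

- **(P1)** $|g|_T\lesssim\|g\|$ for $g\in X_T$.
- **(P2)** If $g\in X_U$ and all elements of $\mathcal B\subseteq T$ lie at least $k\ge1$ generations below $U$, then $|g|_{\mathcal B}\le\rho^k|g|_{U\setminus T}$.
- **(P3)** For $w\in W_T$ there is $w_U\in W_U$ such that $w-w_U$ vanishes on the elements of $U\cap T$, and $|(g,w-w_U)|\lesssim|g|_{U\setminus T}\|w\|$ for all $g\in X_U$.

Property (P1) follows from inverse and trace inequalities. Property (P2) holds because $g$ has no jumps inside elements of $U$, while each bisection multiplies $h_K$ by $2^{-1/d}$. For (P3), apply to the potential of $w$ a Scott–Zhang operator that reproduces it on the elements of $U\cap T$, and integrate by parts elementwise. This is the usual proof of discrete reliability [CKNS, Lemma 3.6].

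**Lemma 8.** *There is $\gamma\in[\rho,1)$ with the following property. If $U\le T$, $g\in X_U$, and all elements of $\mathcal B\subseteq T$ lie at least $k$ generations below $U$, then $|P_Tg|_{\mathcal B}\lesssim\gamma^k\|g\|$.*

*Proof.* For $k\le0$ this follows from (P1), so let $k\ge1$. With $V_i$ from Lemma 5, put
$$r_i=g-P_{V_i}g,\qquad w_i=P_Tg-P_{V_i}g,\qquad b_i=|r_i|_{V_i\setminus T},\qquad e_i=\|w_i\|.$$
We have $e_i^2=(r_i,w_i)$ and $r_i\perp W_{V_i}$. So (P3) gives $e_i\lesssim b_i$.

By Lemma 5, $V_{i+1}\setminus T\subseteq V_{i+1}\setminus V_i$ and $V_i\setminus V_{i+1}=V_i\setminus T$. Orthogonality gives $\|r_{i+1}-r_i\|^2=e_i^2-e_{i+1}^2$. Hence (P1) and (P2) imply $b_{i+1}\le\rho b_i+C(e_i^2-e_{i+1}^2)^{1/2}$. By convexity of the square,
$$b_{i+1}^2\le\rho b_i^2+C'(e_i^2-e_{i+1}^2).$$
Thus $\Delta_i=b_i^2+C'e_i^2$ satisfies $\Delta_{i+1}\le\Delta_i-(1-\rho)b_i^2$. Since $\Delta_i\lesssim b_i^2$, the sequence $\Delta_i$ decreases geometrically, starting from $\Delta_0\lesssim\|g\|^2$.

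Let $i$ be the largest integer with $ig_*<k$. Then $\mathcal B\subseteq T\setminus V_i$ by Lemma 5. Since $P_Tg=g-r_i+w_i$, properties (P1) and (P2) give
$$|P_Tg|_{\mathcal B}\lesssim\rho^k\|g\|+b_i+e_i .$$
The right-hand side decays geometrically in $k$. ∎

Now let $T\le\hat T$ with $T\ne\hat T$, and let $L\ge g_*$ be an integer. Define $\mathcal R_L$ as the set of all $K\in T$ such that $\operatorname{gen}K<2L$, or such that some $K'\in T\setminus\hat T$ satisfies
$$|\operatorname{gen}K-\operatorname{gen}K'|\le L\quad\text{and}\quad\operatorname{dist}(K,K')\le2^{L/d}h_K .$$
Then $\mathcal N_T(T\setminus\hat T)\subseteq\mathcal R_L$. By comparing volumes, each $K'$ accounts for $\lesssim2^L$ elements in each of at most $2L+1$ generations. At most $4^L|T_0|$ elements have generation less than $2L$. Hence
$$|\mathcal R_L|\le C_L|T\setminus\hat T|. \tag{7}$$

For $y\in L^2(\Omega)^d$ put
$$\|y\|_*=\|y\|+\sup_{n\ge0}2^{n/d}\|y-\Pi_{Q_n}y\| .$$

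**Proposition 9.** *If $w\in W_{\hat T}$ and $w+y\perp W_T$, then*
$$|w|_{T\setminus\mathcal R_L}+|\Pi_{\hat T}y|_{T\setminus\mathcal R_L}\lesssim L\gamma^L\big(\|w\|+\|y\|_*\big).$$

*Proof.* Write $\mathcal A=T\setminus\hat T$ and $\mathcal B=T\setminus\mathcal R_L$. Let $H=\bigoplus_{K\in T}\big(L^2(K)\times L^2(\partial K)\big)$. For $\mathcal C\subseteq T$, let $\mathbf 1_{\mathcal C}$ be the projection onto the components in $\mathcal C$.

Let $J:X_T\to H$ collect the weighted volume and jump terms in the definition of $|g|_K$, so that $\|\mathbf 1_{\mathcal C}Jg\|=|g|_{\mathcal C}$. By (P1), $\|J\|\lesssim1$. The operator $G=JP_TJ^*$ on $H$ is self-adjoint.

**Step 1: decay of the blocks of $G$.** Let $\emptyset\ne\mathcal C\subseteq T$ consist of elements of generation $i$. Suppose each element $K$ of $\mathcal D\subseteq T$ satisfies
$$\operatorname{gen}K\ge i+k\qquad\text{or}\qquad\operatorname{dist}\big(K,\textstyle\bigcup\mathcal C\big)\ge2^{k/d}h_K .$$
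We claim that
$$\|\mathbf 1_{\mathcal C}G\mathbf 1_{\mathcal D}\|=\|\mathbf 1_{\mathcal D}G\mathbf 1_{\mathcal C}\|\lesssim\gamma^k. \tag{8}$$

Start from $T_0$. As long as the current mesh contains a proper ancestor $K_1$ of an element of $\mathcal N_T(\mathcal C)$, apply Refine to $\{K_1\}$. This ends with a mesh $U\le T$ such that $\mathcal N_T(\mathcal C)\subseteq U$.

Each such $K_1$ intersects $\bigcup\mathcal C$ and has generation less than $i+g_*$. An element $K'$ created by refining $K_1$ satisfies $\operatorname{diam}K_1+\operatorname{dist}(K',K_1)\lesssim h_{K'}$ by (F3). So every $K'\in U$ satisfies
$$\operatorname{gen}K'\le i+g_*,\qquad\operatorname{dist}\big(K',\textstyle\bigcup\mathcal C\big)\lesssim h_{K'};$$
for $K'\in T_0$ this is trivial.

Let $K\in\mathcal D$ be contained in $K'\in U$. In the first alternative, $\operatorname{gen}K-\operatorname{gen}K'\ge k-g_*$. In the second, $2^{k/d}h_K\lesssim h_{K'}$. In both cases $K$ lies at least $k-C$ generations below $U$, for a constant $C$.

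Let $x=\mathbf 1_{\mathcal C}x\in H$. The field $J^*x\in X_T$ vanishes outside the elements of $\mathcal N_T(\mathcal C)$, so $J^*x\in X_U$. Lemma 8 gives
$$\|\mathbf 1_{\mathcal D}Gx\|=|P_TJ^*x|_{\mathcal D}\lesssim\gamma^k\|x\|.$$
Together with self-adjointness, this proves (8).

**Step 2: summing the blocks.** Let $\mathcal A_i$ and $\mathcal B_j$ be the subsets of generation $i$ and $j$. Then
$$\|\mathbf 1_{\mathcal B_j}G\mathbf 1_{\mathcal A_i}\|\lesssim\gamma^{\max\{L,|i-j|\}}.$$
For $|i-j|>L$, this is (8) with the first alternative, taking for $\mathcal C$ the set of smaller generation. For $|i-j|\le L$, it is (8) with the second alternative and $\mathcal C=\mathcal A_i$, by the definition of $\mathcal R_L$.

For fixed $n\in\mathbb Z$, the blocks with $j-i=n$ act between mutually orthogonal subspaces. So the norm of their sum is the largest of their norms. Therefore
$$\|\mathbf 1_{\mathcal B}G\mathbf 1_{\mathcal A}\|\lesssim\sum_{n\in\mathbb Z}\gamma^{\max\{L,|n|\}}\lesssim L\gamma^L .$$

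**Step 3: the case $y=0$.** Apply (P3) to the pair $T\le\hat T$ and write $w=w_T+\psi$. Then $|(g,\psi)|\lesssim\|\mathbf 1_{\mathcal A}Jg\|\,\|w\|$ for all $g\in X_T$. By the Riesz theorem on the range of $\mathbf 1_{\mathcal A}J$, there is $x=\mathbf 1_{\mathcal A}x$ with $\|x\|\lesssim\|w\|$ and $(g,\psi)=(g,J^*x)$ for all $g\in X_T$.

Since $w\perp W_T$, we have $w_T=-P_T\psi=-P_TJ^*x$. The field $\psi$ vanishes on the elements of $\mathcal B$ and on their neighbours. Hence
$$|w|_{\mathcal B}=|w_T|_{\mathcal B}=\|\mathbf 1_{\mathcal B}Gx\|\lesssim L\gamma^L\|w\| .$$

**Step 4: general $y$.** We have $w=(w-P_Tw)-P_Ty$, and Step 3 applies to $w-P_Tw$. It remains to bound $|P_Ty|_{\mathcal B}+|\Pi_{\hat T}y|_{\mathcal B}$.

Split $y=y_1+y_2$ with $y_1=\Pi_{Q_L}y$. By (P1), the contribution of $y_2$ is $\lesssim\|y_2\|\le2^{-L/d}\|y\|_*\le\gamma^L\|y\|_*$.

For $V\in\{T,\hat T\}$ we have $\Pi_Vy_1\in X_{V\wedge Q_L}$. Indeed, an element of $V\wedge Q_L$ either belongs to $V$, or belongs to $Q_L$ and is a union of elements of $V$; in the latter case $\Pi_Vy_1=y_1$ on it.

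The elements of $\mathcal B\subseteq T\cap\hat T$ have generation at least $2L$, so they lie at least $L$ generations below $V\wedge Q_L$. Since $P_Ty_1=P_T\Pi_Ty_1$, Lemma 8, (P2) and (P1) give
$$|P_Ty_1|_{\mathcal B}+|\Pi_{\hat T}y_1|_{\mathcal B}\lesssim\gamma^L\|y\| .$$
This completes the proof. ∎

## 7. Proof of Theorem 3

We verify the hypotheses of Theorem 1(b), with constants independent of $f$. Axioms (B1\*) and (B2) hold, with $\Lambda_6=1$, because bisection does not increase $\mu^2$.

For $T\le\hat T$ write $e_u=u_{\hat T}-u_T$ and $e_p=p_{\hat T}-p_T$. Define $\delta(T,\hat T)$ as $\|\nabla e_u\|$ in (I) and as $\|e_p\|_{H(\operatorname{div})}$ in (II). In (III), define
$$\delta^2(T,\hat T)=\|\operatorname{div}e_p\|^2+\|e_p-\nabla e_u\|^2\approx\|e_p\|_{H(\operatorname{div})}^2+\|\nabla e_u\|^2 .$$

Axioms (A1) and (A2), and the following equivalences, are known. See [CKNS, CFPP] for (I), [CPS; CR, Section 5] for (II), and [CP; CR, Section 6] for (III).
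$$\sigma^2(T)\approx\begin{cases}\|\nabla(u-u_T)\|^2+\sum_{K\in T}h_K^2\min_{v\in P_{m-1}}\|f-v\|_K^2&\text{in (I)},\\[2pt] \|p-p_T\|_{H(\operatorname{div})}^2+\|u-u_T\|^2&\text{in (II)},\\[2pt] \|p-p_T\|_{H(\operatorname{div})}^2+\|\nabla(u-u_T)\|^2&\text{in (III)}.\end{cases} \tag{9}$$

**Axioms (M) and (QM).** Each method is quasi-best in the norm appearing in (9). Global best errors are equivalent to local ones, by Veeser [V] and by Ern, Gudi, Smears and Vohralík [EGSV]:
$$\min_{v\in\mathcal S^m_0(T)}\|\nabla(u-v)\|^2\approx\sum_{K\in T}\min_{v\in P_m}\|\nabla(u-v)\|_K^2,$$
$$\min_{q\in RT_0(T)}\|p-q\|^2_{H(\operatorname{div})}\approx\sum_{K\in T}\Big(\min_{q\in RT_0(K)}\|p-q\|_K^2+\|f-\bar f_K\|_K^2\Big).$$
The best $L^2$ error in $P_0(T)$ is local by definition. In all three cases, therefore,
$$\sigma^2(T)\approx\sum_{K\in T}\beta(K), \tag{10}$$
where $\beta(K)\ge0$ depends on $K$ but not on $T$. By Lemma 4, $T\wedge S\subseteq T\cup S$, so (10) implies (M). The sum in (10) does not increase under bisection, which gives (QM).

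**Axiom (A4).** In (I) and (III), $\delta^2$ telescopes by Galerkin orthogonality, and (9) gives $\Lambda_4(n)\lesssim1$.

In (II), put $d_j=p_{j+1}-p_j$. The error equation $(p-p_{j+1},d_j)=-(u-u_{j+1},\operatorname{div}d_j)$ gives
$$\|d_j\|^2=\|p-p_j\|^2-\|p-p_{j+1}\|^2+2(u-u_{j+1},\operatorname{div}d_j).$$
Moreover, $\|\operatorname{div}d_j\|^2=\mu_j^2-\mu_{j+1}^2$, and $\|u-u_{j+1}\|\lesssim\sigma_\ell$ for $j\ge\ell$. Summing over $\ell\le j<\ell+n$ and using the Cauchy–Schwarz inequality gives $\Lambda_4(n)\lesssim\sqrt n$.

**Axiom (C).** If $T=\hat T$, take $\mathcal R=\emptyset$. Otherwise we prove
$$\eta(T,T\setminus\mathcal R_L)\le\eta(\hat T)+CL\gamma^L\delta(T,\hat T). \tag{11}$$
By (9) and (QM), $\delta(T,\hat T)\lesssim\sigma(T)$. So (7) and (11), with $L$ large, imply (C).

Superscripts G and R indicate the setting of Section 6. For $K\in T\cap\hat T$, the triangle inequality gives
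$$|\eta(T,K)-\eta(\hat T,K)|\lesssim\begin{cases}|\nabla e_u|_K^{\rm G}&\text{in (I)},\\ h_K\|e_p\|_K+|e_p|_K^{\rm R}&\text{in (II)},\\ h_K\|\operatorname{div}e_p\|_K+|e_p|_K^{\rm R}+|\nabla e_u|_K^{\rm G}&\text{in (III)}.\end{cases}$$

In (I), $\nabla e_u\perp W_T^{\rm G}$. Proposition 9 with $y=0$ gives (11).

For (II) and (III) we use Section 6 with $m=1$. The terms with the factor $h_K$ satisfy the required bound, because $h_K\lesssim2^{-L}\le\gamma^L$ outside $\mathcal R_L$.

Choose $y\in H^1(\Omega)^2$ with $\operatorname{div}y=\operatorname{div}e_p$ and $\|y\|_{H^1}\lesssim\|\operatorname{div}e_p\|$, for instance by solving a Poisson problem on a disc containing $\Omega$. Let $\hat y\in RT_0(\hat T)$ be its canonical interpolant. Then $\operatorname{div}\hat y=\operatorname{div}e_p$, and $\|y-\hat y\|_K\lesssim h_K\|Dy\|_K$ for $K\in\hat T$. We claim that
$$\|y\|_*+\|\hat y\|_*\lesssim\|y\|_{H^1}\lesssim\delta(T,\hat T).$$
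For $y$, this is the Poincaré inequality. For $\hat y$, consider $K\in Q_n$. If $K$ lies in an element of $\hat T$, then $\hat y$ is affine on $K$. Otherwise $K$ is a union of elements of $\hat T$, and $\|\hat y-\bar y_K\|_K\lesssim h_K\|Dy\|_K$. This proves the claim.

The field $w=e_p-\hat y\in RT_0(\hat T)$ is divergence free. Since $\Omega$ is simply connected, $w\in W^{\rm R}_{\hat T}$.

We next show that $e_p\perp W_T^{\rm R}$. In (II), this follows by testing the discrete equations with divergence-free fields. In (III), Galerkin orthogonality reads
$$(\operatorname{div}e_p,\operatorname{div}q)+(e_p-\nabla e_u,q-\nabla v)=0\quad\text{for all }(q,v)\in RT_0(T)\times\mathcal S_0^1(T). \tag{12}$$
Take $v=0$ and $q\in W_T^{\rm R}$. Since $(\nabla e_u,q)=0$, we get $(e_p,q)=0$.

Proposition 9, applied to $w$ and $\hat y=\Pi_{\hat T}\hat y$, now gives
$$|e_p|^{\rm R}_{T\setminus\mathcal R_L}\le|w|^{\rm R}_{T\setminus\mathcal R_L}+|\hat y|^{\rm R}_{T\setminus\mathcal R_L}\lesssim L\gamma^L\delta(T,\hat T).$$
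This proves (11) for (II).

For (III), take $q=0$ in (12). For all $v\in\mathcal S^1_0(T)$ we obtain
$$(\nabla e_u,\nabla v)=(e_p,\nabla v)=-(\operatorname{div}e_p,v)=(y,\nabla v).$$
So $\nabla e_u-y\perp W_T^{\rm G}$, and Proposition 9 gives $|\nabla e_u|^{\rm G}_{T\setminus\mathcal R_L}\lesssim L\gamma^L\delta(T,\hat T)$. This proves (11) for (III). ∎

## 8. A nonlinear example, and the scope of the results

Consider $-\operatorname{div}A(\nabla u)=f$ with $u\in H_0^1(\Omega)$, where $A(\xi)=\alpha(|\xi|^2)\xi$ is Lipschitz continuous and strongly monotone. Use linear conforming elements, $\mu=0$, and
$$\eta^2(T,K)=h_K^2\|f\|_K^2+h_K\|[A(\nabla u_T)]\cdot\nu\|^2_{\partial K\setminus\partial\Omega}.$$

With $\delta(T,\hat T)=\|\nabla(u_{\hat T}-u_T)\|$, axioms (A1), (A2) and (A3loc), Céa's lemma, and the first line of (9) are standard; see [GMZ]. Axiom (A4) holds for every increasing sequence, because $\delta^2$ is equivalent to the decrease of the convex energy. Céa's lemma and [V] give (10), and hence (M) and (QM). So standard Dörfler marking for this problem is rate optimal for every $\theta<1$ by Theorem 2. It is instance optimal for small $\theta$ by Theorem 1(a).

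As in [CR], all results count elements and assume exact discrete solutions. The constants depend on the parameters and may deteriorate as $\theta\to1$ or $\kappa\to\infty$. In the abstract setting, instance optimality for large parameters is proved only under (C).
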